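# Artin $L$-values at $s=1$ and two conjectures of Chinburg

Claude

*Autonomous unpublished manuscript*

Let $K$ be a global function field of characteristic $p$, and let $L/K$ be a finite Galois extension with group $G$. Chinburg attaches to $L/K$ three classes $\Omega(L/K,i)$, $i=1,2,3$, in the locally free class group $\mathrm{Cl}(\mathbb Z[G])$ (see [5, §4], and [4] for number fields). They measure the Galois structure of the idele class group, the ideles and the $S$-units of $L$. The root numbers of the symplectic characters of $G$ define a fourth class $W_{L/K}$. Chinburg conjectured that the first class vanishes and that the other two equal $W_{L/K}$. For the third class this is a theorem of Burns and Kakde [3]. We prove the two remaining conjectures.

**Theorem.** *For every finite Galois extension $L/K$ of global function fields,*
$$\Omega(L/K,1)=0\qquad\text{and}\qquad \Omega(L/K,2)=W_{L/K}.$$

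Chinburg [5] proved the second equality for tamely ramified extensions, and Burns [2] proved all three conjectures when $p\nmid|G|$. Together, [3] and [5] give the theorem in the tame case. For weakly ramified covers, Fischbacher-Weitz and Köck [10] extended Chinburg's formula for the $p$-adic valuations of epsilon constants. In the wild case one also needs congruences between the values at different characters, and we know of no earlier proof for general wild ramification.

The theorem follows from an exact formula, in a relative $K$-group, for the leading terms at $s=1$ of the Artin $L$-functions of $L/K$ (Theorem 1.5). This formula is the function field form of the conjecture at $s=1$ of Breuning and Burns [1].

Section 1 states the formula and deduces the theorem. Section 2 shows that the trivial character may be ignored, and treats the primes $\ell\ne p$.

In Section 3 we push the cover forward to the affine line, where its unit $F$-crystal is free over $\mathbb Z_p[G]$. We then describe the idele class group by a syntomic complex, using the symbol map of Kato [11]. The technique of passing to a free unit crystal with coefficients, and then computing traces as Dwork did [7], is that of Emerton and Kisin [8]. Their theorem concerns the disc $|p^{-s}|_p\le1$, which does not contain $s=1$. Syntomic complexes were applied to $L$-values over function fields by Kato and Trihan [12].

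Section 4 contains the main step. We resolve a deep subgroup of local units by free $\mathbb Z_p[G]$-modules and map the resolution to the syntomic complex. The resulting changes of basis differ from the identity by completely continuous operators, and their Fredholm determinants come from $K_1(\mathbb Z_p[G])$. This gives the required congruences. Maps tangent to the identity play a similar role in Taelman's class number formula [16]. Section 5 proves the trace formula used in Section 4.

## 1. Notation and statement of results

(1.1) Let $\mathbb F_q$ be the constant field of $K$. Let $S$ be a finite nonempty set of places of $K$ containing those that ramify in $L$. Put $K_S=\prod_{v\in S}K_v$ and $L_S=L\otimes_KK_S$. Let $B$ be the ring of elements of $L$ integral outside $S$, and $C_L$ the idele class group. We abbreviate "cohomologically trivial" to c.t.

Let $\chi$ be an irreducible character of $G$, with representation $V_\chi$ and central idempotent $e_\chi$. We write $e$ for the idempotent of the trivial character. For a left $G$-module $M$ put $M_\chi=\mathrm{Hom}_G(V_\chi,M\otimes F)$, where $F$ is a splitting field of characteristic zero. For an endomorphism $u$ of $M$ put $\det_\chi u=\det(u\mid M_\chi)$ and $\mathrm{Det}\,u=\sum_\chi(\det_\chi u)e_\chi$.

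With $\mathrm{Fr}_v\in G$ an arithmetic Frobenius and degrees taken over $\mathbb F_p$, set
$$Z(\chi,T)=\prod_{v\notin S}\det(1-\mathrm{Fr}_vT^{\deg v}\mid V_\chi)^{-1},\qquad L_S(\chi,s)=Z(\chi,p^{-s}).$$
Consider the functions on a geometric fibre of $\operatorname{Spec}B$ over $v$. On their $\chi$-part, pull-back by Frobenius acts as the transpose of $\mathrm{Fr}_v$. So $Z(\chi,T)$ is the $L$-function of the $\chi$-part of the direct image of the constant sheaf. Define
$$\zeta_S^*=\lim_{s\to1}(1-q^{1-s})L_S(1,s)\,e+\sum_{\chi\ne1}L_S(\chi,1)\,e_\chi .$$
This is a central unit of $\mathbb Q[G]$. By the Euler product, its components at real characters are positive.

(1.2) We recall some $K$-theory; see [1, §2]. There is an exact sequence
$$K_1(\mathbb Z[G])\to K_1(\mathbb Q[G])\xrightarrow{\ \partial\ }K_0(\mathbb Z[G],\mathbb Q)\to K_0(\mathbb Z[G]),$$
and similarly over $\mathbb Z_\ell$, where $\partial$ is surjective. The group $K_0(\mathbb Z[G],\mathbb Q)$ is the direct sum of the groups $K_0(\mathbb Z_\ell[G],\mathbb Q_\ell)$.

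The map $\mathrm{Det}$ identifies $K_1(\mathbb Q_\ell[G])$ with the central units of $\mathbb Q_\ell[G]$. It identifies $K_1(\mathbb Q[G])$ with the central units of $\mathbb Q[G]$ that are positive at symplectic characters. In particular $\partial(\zeta_S^*)$ is defined.

A perfect complex $D$ with cohomology in degrees $0$ and $1$, together with an isomorphism $\lambda:H^0(D)_{\mathbb Q}\to H^1(D)_{\mathbb Q}$, has a refined Euler characteristic $[D,\lambda]$ in the relative group. Its image in $K_0(\mathbb Z[G])$ is the usual Euler characteristic. We fix the sign as follows: if $D=[P\xrightarrow{u}P]$ with $P$ projective, then
$$[D,\lambda]=-\partial(u\oplus\lambda).$$
Here $u\oplus\lambda$ is the automorphism of $P_{\mathbb Q}$ given, after choosing splittings, by $\lambda$ on the kernel of $u$ and by $u$ on a complement. We write $[M]$ for the class of a finite c.t. module $M$ placed in degree $0$. Thus $[\operatorname{coker}u]=\partial(u)$ when $u$ is injective.

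(1.3) A compact open $G$-stable subgroup $\mathcal L\subset L_S$ is *admissible* if it is c.t. and
$$\mathcal L\cdot\mathcal L\subset\varpi\mathcal L\subset\mathcal L$$
for some $\varpi\in K_S^\times$ of positive valuation at every place of $S$. For example, let $b$ generate a normal basis of $L/K$ and let $\mathcal O_S=\prod_{v\in S}\mathcal O_v$. Then $\varpi^n\mathcal O_S[G]b$ is admissible for large $n$.

The group $1+\mathcal L$ is filtered by the subgroups $1+\varpi^i\mathcal L$, with quotients $\mathcal L/\varpi\mathcal L$, so it is c.t. Hence $U_{\mathcal L}=(1+\mathcal L)\times\prod_{w\nmid S}\mathcal O_w^\times$ is a c.t. subgroup of $C_L$. Put
$$C_{\mathcal L}=C_L/U_{\mathcal L},\qquad H_{\mathcal L}=L_S/(B+\mathcal L).$$
The first group is finitely generated of rank one. The second is finite, and it is c.t. because $L_S$, $B$ and $\mathcal L$ are c.t. and $B\cap\mathcal L=0$. If $\mathcal L$ is an $\mathcal O_S$-module, it defines a vector bundle on the curve of $K$ with $H^0=0$ and $H^1=H_{\mathcal L}$.

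(1.4) By Tate's theorem, the fundamental class in $H^2(G,C_L)=H^2(G,C_{\mathcal L})$ is represented by an exact sequence
$$0\to C_{\mathcal L}\to M^0\to M^1\to\mathbb Z\to0$$
with $M^0$ and $M^1$ finitely generated and c.t. The class of such a sequence means the image of $1$ under the two connecting maps. Let $E_{\mathcal L}=[M^0\to M^1]$. Define $\lambda:C_{\mathcal L}\to\mathbb Z$ by $\lambda(y)=\log_q\|y\|_L$, where $\|\cdot\|_L$ is the idele norm.

**Theorem 1.5.** *For all $L/K$, all $S$ as in (1.1) and all admissible $\mathcal L$,*
$$[E_{\mathcal L},\lambda]-[H_{\mathcal L}]=\partial(\zeta_S^*)\quad\text{in }K_0(\mathbb Z[G],\mathbb Q).$$

(1.6) Up to an overall sign, which is immaterial here, Chinburg's first invariant is
$$\Omega(L/K,1)=(M^0)-(M^1)-(H_{\mathcal L})\in\mathrm{Cl}(\mathbb Z[G]).$$
The second is formed in the same way from $L_S^\times/(1+\mathcal L)$ and the local fundamental classes. The third is the Euler characteristic of a Tate sequence for $B^\times$, with $S$ large. They satisfy $\Omega(L/K,2)=\Omega(L/K,1)+\Omega(L/K,3)$ [5, §4].

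**Corollary 1.7.** *We have $\Omega(L/K,1)=0$ and $\Omega(L/K,2)=W_{L/K}$.*

*Proof.* In $K_0(\mathbb Z[G])$, the left side of Theorem 1.5 maps to $\Omega(L/K,1)$ and the right side maps to zero. Hence $\Omega(L/K,2)=\Omega(L/K,3)$. By [3], $\Omega(L/K,3)=W_{L/K}$ for every Galois extension of global function fields. ∎

This is our only use of [3].

## 2. Preliminaries on Euler characteristics

(2.1) Put $\Delta(L/K)=[E_{\mathcal L},\lambda]-[H_{\mathcal L}]-\partial(\zeta_S^*)$. The next two lemmas parallel the number field case in [1].

**Lemma 2.2.** *The class $\Delta(L/K)$ does not depend on $\mathcal L$ or $S$.*

*Proof.* Shrinking $U_{\mathcal L}$ to a subgroup with finite c.t. quotient $M$ adds $[M]$ to $[E_{\mathcal L},\lambda]$. Suppose $\mathcal L_1,\mathcal L_2$ are admissible and $\mathcal L_1\cdot\mathcal L_1\subset\mathcal L_2\subset\mathcal L_1$. Then $(1+\mathcal L_1)/(1+\mathcal L_2)\cong\mathcal L_1/\mathcal L_2$, so the two lattices give the same $\Delta$.

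This applies to $\mathcal L$ and $\varpi\mathcal L$. If $\mathcal L'$ is admissible for the same $\varpi$, choose $k\geq0$ with $\varpi^k\mathcal L\subset\mathcal L'$. Then it also applies to $\varpi^n\mathcal L'$ and $\varpi^{n+k}\mathcal L$ for large $n$. Finally, given $\varpi$ and $\varpi'$, the lattice $(\varpi\varpi')^n\mathcal O_S[G]b$ is admissible for both when $n$ is large. So $\Delta$ is independent of $\mathcal L$.

Now add a place $v$ to $S$, and replace $\mathcal L$ by $\mathcal L\times\prod_{w|v}\mathfrak m_w$. Let $k_w$ be the residue field at $w$. The three terms in (2.1) increase respectively by
$$\Big[\bigoplus_{w|v}k_w^\times\Big]=\partial(Nv-\mathrm{Fr}_v),\qquad\Big[\bigoplus_{w|v}k_w\Big]=\partial(Nv),\qquad\partial(1-\mathrm{Fr}_v/Nv).$$
These changes cancel. ∎

**Lemma 2.3.** *If $H$ is normal in $G$, the image of $\Delta(L/K)$ in $K_0(\mathbb Z[G/H],\mathbb Q)$ is $\Delta(L^H/K)$.*

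*Proof.* On c.t. modules the projection is given by taking $H$-invariants. The lattice $\mathcal L^H$ is admissible for $L^H/K$. Cohomological triviality gives $C_{\mathcal L}^H=C_{\mathcal L^H}$ and $H_{\mathcal L}^H=H_{\mathcal L^H}$.

The norm of $H$ identifies $H^1(E_{\mathcal L}^H)$ with $\mathbb Z$, and the map to $H^1(E_{\mathcal L})$ is then multiplication by $|H|$. So the class of $E_{\mathcal L}^H$ inflates to $|H|$ times the fundamental class of $L/K$. Inflation is injective here, so this class is the fundamental class of $L^H/K$.

The trivializations agree because $\|y\|_L=\|y\|_{L^H}^{|H|}$ for $y\in C_{L^H}$. The $L$-functions are invariant under inflation. ∎

**Lemma 2.4.** *If $L=K\mathbb F_{q^n}$, then $\Delta(L/K)=0$.*

*Proof.* Let $\sigma\in G$ be the $q$-power Frobenius on constants, and take $\mathcal L=\prod_{w|S}\mathfrak m_w$. Let $J/\mathbb F_q$ be the generalized Jacobian of $K$ with reduced modulus $S$. It is semiabelian. Let $\alpha$ run over the eigenvalues of its Frobenius endomorphism $\pi$.

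Choose $y\in C_K$ of degree one. Then $C_{\mathcal L}=\mathbb Zy\oplus J(\mathbb F_{q^n})$. The fundamental class is represented by the cocycle sending $(\sigma^i,\sigma^j)$, for $0\le i,j<n$, to $y$ if $i+j\ge n$ and to $0$ otherwise. Hence
$$E_{\mathcal L}\cong[\mathbb Z[G]\xrightarrow{\sigma-1}\mathbb Z[G]]\oplus J(\mathbb F_{q^n}),$$
where $y$ corresponds to $ne$, and $H^1$ is identified with $\mathbb Z$ by the augmentation. Since $\lambda(y)=-n$, the first summand contributes $-\partial(\sigma-1-e)$.

For every prime $\ell$, the $\ell$-part of $J(\mathbb F_{q^n})$ is the cokernel of $\pi-\sigma$ on $T_\ell(J(\overline{\mathbb F}_q))\otimes\mathbb Z_\ell[G]$. For $\ell=p$ only the $p$-adic units among the $\alpha$ occur in this Tate module, but the product of the remaining factors $\alpha-\sigma$ is a unit of $\mathbb Z_p[G]$. So
$$[J(\mathbb F_{q^n})]=\partial\prod_\alpha(\alpha-\sigma).$$
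The module $H_{\mathcal L}$ is free of rank $\dim J$ over $\mathbb F_q[G]$, and $\prod\alpha=\pm q^{\dim J}$. Finally $L_S(1,s)=(1-q^{1-s})^{-1}\prod(1-q^{1-s}/\alpha)$, which gives
$$\zeta_S^*=(1-\sigma+e)^{-1}\prod_\alpha(1-\sigma/\alpha).$$
The lemma follows because $\partial(-1)=0$. ∎

(2.5) Fix a prime $\ell$. A prime on a class denotes its image in the relative $K$-group of $\mathbb Z_\ell[G]\to(1-e)\mathbb Q_\ell[G]$. Since $\partial$ is surjective over $\mathbb Z_\ell$, the classes with zero image are those of the form $\partial(1+(u-1)e)$ with $u\in\mathbb Q_\ell^\times$.

A perfect complex $D$ such that $D_\chi$ is acyclic for all $\chi\ne1$ has a class $[D]'$ in this group. No trivialization is needed, and the class is additive in distinguished triangles.

**Proposition 2.6.** *Suppose that for every finite Galois extension $L$ of $K$ there are $S$, $\mathcal L$ and a perfect complex $D$ of $\mathbb Z_\ell[G]$-modules such that:*

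*(a) $H^0(D)\cong C_{\mathcal L}\otimes\mathbb Z_\ell$, $H^1(D)\cong\mathbb Z_\ell$ with trivial action, and the other cohomology groups vanish;*

*(b) $[D]'=\partial(\zeta_S^*)'+[H_{\mathcal L}]'$.*

*Then the $\ell$-component $\Delta(L/K)_\ell$ vanishes for every $L$.*

*Proof.* Complexes satisfying (a) are classified by the cyclic group $H^2(G,C_{\mathcal L}\otimes\mathbb Z_\ell)$. A perfect complex has no Tate cohomology, so its class generates this group. Two generators differ by an element of $\mathbb Z_\ell^\times$. Thus $D\cong E_{\mathcal L}\otimes\mathbb Z_\ell$, and (b) gives $\Delta(L/K)'=0$ for every $L$.

Fix $L$. Let $n>1$ be a power of $\ell$ divisible by the $\ell$-part of $|G|$, and put $\tilde L=L\mathbb F_{q^n}$. Then $\Delta(\tilde L/K)_\ell=\partial(1+(u-1)\tilde e)$ for some $u$, where $\tilde e$ is the trivial idempotent for $\tilde L/K$.

Project to $\mathrm{Gal}(K\mathbb F_{q^n}/K)$. By Lemmas 2.3 and 2.4, the image of $1+(u-1)\tilde e$ is a unit of the integral group ring. This forces $u\in1+n\mathbb Z_\ell$. Projecting instead to $G$ gives $\Delta(L/K)_\ell=\partial(1+(u-1)e)$. This is zero, since $1+(u-1)e\in\mathbb Z_\ell[G]^\times$. ∎

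(2.7) For $\ell\ne p$ the hypothesis is easily verified. Put $V=\operatorname{Spec}B$, $\overline V=V\otimes_{\mathbb F_p}\overline{\mathbb F}_p$ and $D=R\Gamma_c(V,\mathbb Z_\ell(1))[2]$. Since $G$ acts freely on $V$, the complex $R\Gamma_c(\overline V,\mathbb Z_\ell(1))$ is perfect over $\mathbb Z_\ell[G]$ [6]. If $\Phi$ is the geometric Frobenius on it, then $D[-2]$ is the fibre of $1-\Phi$.

Duality and class field theory give $H^1(D)=\mathbb Z_\ell$ and $H^0(D)=C_{\mathcal L}\otimes\mathbb Z_\ell$, because $1+\mathcal L$ is a pro-$p$ group. The other groups vanish, since $H^0_c(\overline V,\mathbb Z_\ell(1))=0$ and $H^1_c(\overline V,\mathbb Z_\ell(1))$ is torsion-free with negative weights. Grothendieck's trace formula gives, for $\chi\ne1$,
$$\prod_i\det\nolimits_\chi\big(1-\Phi\mid H^i_c(\overline V,\mathbb Q_\ell(1))\big)^{(-1)^{i+1}}=L_S(\chi,1).$$
This is (b), as $H_{\mathcal L}$ is a $p$-group. It remains to construct $D$ for $\ell=p$.

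## 3. Idele classes and unit $F$-crystals

(3.1) Enlarge $S$ so that $\mathrm{Pic}(B)=0$. Choose a separating element $x_0\in K$. Choose $k$ so that $\mathbb P^1(\mathbb F_{p^k})$ contains the branch points of $x_0$ and the image of $S$. Put $x_1=x_0^{p^k}-x_0$ and $x=x_1^p+x_1^{-1}$, and enlarge $S$ to the set of poles of $x$. Then $B$ is finite étale over $\mathbb F_p[x]$, and projective over $\mathbb F_p[G][x]$.

In fact $B$ is free of rank $m=[K:\mathbb F_p(x)]$ over $\mathbb F_p[G][x]$. Modulo a nilpotent ideal, this ring is a product of matrix rings over principal ideal domains. Its finitely generated projective modules are therefore determined by their generic fibres, and the generic fibre $L$ is free by the normal basis theorem.

Put $\Lambda=\mathbb Z_p[G]$. Let $R^\dagger\subset\mathbb Z_p[[x]]$ be the ring of series converging on some disc of radius greater than one. Reduction modulo $p$ is an equivalence between finite étale algebras over $R^\dagger$ and over $\mathbb F_p[x]$ [9]. So $B$ lifts to a finite étale $R^\dagger$-algebra $B^\dagger$ with an action of $G$. The endomorphism $x\mapsto x^p$ of $R^\dagger$ extends uniquely to a lift $\varphi$ of Frobenius on $B^\dagger$, and $\varphi$ commutes with $G$. By Nakayama's lemma, a basis of $B$ lifts to a basis $b_1,\dots,b_m$ of $B^\dagger$ over $R^\dagger[G]$.

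(3.2) Let $t=1/x$, and let $\mathcal O$ be the $p$-adic completion of $\mathbb Z_p((t))$. Put $A=\mathcal O\otimes_{R^\dagger}B^\dagger$, so that $A/p=L_S$. Let $\widehat B\subset A$ be the $p$-adic completion of $B^\dagger$. Using the basis $b_r$, we write elements of $A$ as series $\sum_{i\in\mathbb Z}y_it^i$, with $y_i\in\Lambda^m$ and $y_i\to0$ as $i\to-\infty$. Define compact $\Lambda$-modules
$$Q=A/\widehat B=\prod_{i\ge1}\Lambda^mt^i,\qquad Q'=A\,\frac{dt}t\Big/\widehat B\,dx=\prod_{i\ge0}\Lambda^mt^i\,\frac{dt}t .$$
Put $\varphi'(y\,dt/t)=\varphi(y)\,dt/t$, so that $d\varphi=p\varphi'd$. Let $\Sigma$ be the complex
$$Q\longrightarrow Q\oplus Q'\longrightarrow Q'$$
in degrees $0,1,2$, with differentials
$$y\mapsto((p-\varphi)y,\ p\,dy),\qquad(z,\omega)\mapsto dz-(1-\varphi')\omega.$$

For $u\in A^\times$ put $\theta(u)=p^{-1}\log(u^p/\varphi u)\in A$. The pair $(\theta(u),du/u)$ is a cocycle of $\Sigma$. It is zero if $u\in\widehat B^\times$, and it is the coboundary of $p^{-1}\log u$ if $u\in1+pA$. This holds for $p=2$ as well. We obtain a $G$-equivariant *symbol map* from $C=L_S^\times/B^\times$ to $H^1(\Sigma)$. Since $\mathrm{Pic}(B)=0$, we have $C/(1+\mathcal L)=C_{\mathcal L}$ for every admissible $\mathcal L$.

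**Proposition 3.3.** *We have $H^0(\Sigma)=0$, and $H^2(\Sigma)\cong\mathbb Z_p$ with trivial action. The symbol map induces an isomorphism $\varprojlim C/p^n\cong H^1(\Sigma)$.*

*Proof.* Let $\mathcal C$ be the Cartier operator, so that $\mathcal C\varphi'=1$ modulo $p$. The projection in degree one and $\mathcal C$ in degree two define a map
$$\Sigma/p\longrightarrow[\,Q'/p\xrightarrow{1-\mathcal C}Q'/p\,],$$
with target in degrees $1,2$. This is a quasi-isomorphism. Indeed, for $R=B$ and for $R=L_S$ the corresponding map is surjective, and its kernel is the acyclic complex $R\to R\to dR$, whose first map is Frobenius up to sign.

By Serre duality, the pairing $(b,\omega)\mapsto\sum_{w|S}\mathrm{Tr}_{k_w/\mathbb F_p}\mathrm{res}_w(b\omega)$ identifies $Q'/p$ with the dual of $B$. Under it, $\mathcal C$ is dual to Frobenius. Hence $H^0(\Sigma/p)=0$ and $H^2(\Sigma/p)=\mathbb F_p$, while $H^1(\Sigma/p)$ is dual to
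$$B/\{b^p-b\}=H^1(\operatorname{Spec}B,\mathbb F_p).$$
For $\omega=du/u$ the pairing is the Artin–Schreier reciprocity pairing [15, XIV, §5]. So class field theory shows that the symbol map gives $C/p\cong H^1(\Sigma/p)$.

The groups $H^i(\Sigma)$ are pro-$p$ groups, and there are exact sequences
$$0\to H^i(\Sigma)/p\to H^i(\Sigma/p)\to H^{i+1}(\Sigma)[p]\to0 .$$
Thus $H^0(\Sigma)=0$, $H^1(\Sigma)$ is torsion-free, and $H^2(\Sigma)$ is procyclic.

The map $\mathrm{res}_t\circ\mathrm{Tr}_{A/\mathcal O}:Q'\to\mathbb Z_p$ is $G$-invariant, kills coboundaries, and is nonzero modulo $p$. It therefore identifies $H^2(\Sigma)$ with $\mathbb Z_p$. It follows that $\varprojlim C/p^n\to H^1(\Sigma)$ is bijective modulo $p$. Both groups are $p$-adically complete and the target is torsion-free, so the map is bijective. ∎

## 4. Proof of Theorem 1.5

(4.1) For a positive integer $c$ and $y=\sum y_it^i\in A$, put
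$$w(y)=\inf_i\,\big(i+c\,v_p(y_i)\big).$$
Define $w$ on forms by using the basis $dt/t$. By overconvergence we may fix $c$ so that $w>-\infty$ on the finitely many elements $(gb_r)(g'b_s)$, $\varphi(b_r)$ and $db_r$, where $g,g'\in G$.

We write $O(j)$ for an element with $w\ge j-\kappa$. The constant $\kappa$ is independent of $j$ and of the integer $N$ below. Then $O(i)O(j)=O(i+j)$, and $py=O(j)$ implies $y=O(j)$. For $z=t^jb_r$ with $j\ge0$,
$$z=O(j),\qquad dz=O(j),\qquad\varphi z=O(2j).$$

Only finitely many constants $\kappa$ will occur, and we fix an integer $N$ that is large compared with all of them. Let $Q_j$ and $Q_j'$ be the submodules of series supported in degrees at least $j$. Write
$$Q=P\oplus Q_N,\qquad Q'=P'\oplus Q_N',$$
where $P$ and $P'$ are the finite free $\Lambda$-modules of series supported in degrees less than $N$.

Regard $Q_N$ also as a submodule of $A$, and let $\mathcal L$ be its image in $L_S$. Then $\mathcal L$ is admissible with $\varpi=t$, and $H_{\mathcal L}=P/pP$.

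(4.2) A continuous $\Lambda$-linear map $u$ between the modules $Q$, $Q'$ has blocks $u_{ij}\in\mathrm{End}_\Lambda(\Lambda^m)$, taking degree $j$ to degree $i$. Call $u$ *small* if there are constants $c'>0$ and $\kappa'$ such that
$$i+c'v_p(u_{ij})\ge2j-\kappa'\quad\text{for all }i,j.$$
The constant $c'$ may be increased freely. By (4.1), $\varphi$ and $\varphi'$ are small.

Pass to $\chi$-parts and rescale the bases, so that $u_{ij}$ is multiplied by $p^{(i-j)/c'}$. The entries in column $j$ then have valuation at least $(j-\kappa')/c'$. Thus small maps and their scalar multiples have completely continuous matrices in the sense of Serre [14]. For $c'\ge c$, the rescaled matrix of $d$ is bounded.

We use the following facts from [14, §5]. For completely continuous $u$, the Fredholm determinant $\det_\chi(1-Tu)$ is entire. It is the limit of the determinants of the finite truncations, and it equals $\exp(-\sum_n\mathrm{Tr}_\chi(u^n)T^n/n)$. Fredholm determinants are multiplicative, and $\det_\chi(1-uv)=\det_\chi(1-vu)$ for bounded $v$.

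**Lemma 4.3.** *Let $u$ be a small endomorphism of $Q$ or $Q'$ with $u_{ij}\equiv0\pmod p$ for $i\le j$. Then $1+u$ is an automorphism, and $\mathrm{Det}(1+u)\in\mathrm{Det}\,K_1(\Lambda)$.*

*Proof.* Modulo $p$, the map $1+u$ and its truncations are unitriangular. Hence they are all invertible. So $\mathrm{Det}(1+u)$ is a limit of elements of $\mathrm{Det}\,K_1(\Lambda)$. As $\Lambda$ is semilocal, this group equals $\mathrm{Det}(\Lambda^\times)$, which is compact. ∎

We need the following form of the trace formula of Dwork and Monsky [7], [13]. It is proved in Section 5.

**Proposition 4.4.** *For every $\chi$,*
$$Z(\chi,T)=\frac{\det_\chi(1-T\varphi\mid Q)}{\det_\chi(1-pT\varphi'\mid Q')}.$$

(4.5) We now resolve $1+\mathcal L$. Define a $\Lambda$-linear map from $Q_N$ to the units of $A$ by
$$\varepsilon\Big(\sum_{j\ge N,\,r}\mu_{j,r}\,t^jb_r\Big)=\prod_{j\ge N,\,r}(1+t^jb_r)^{\mu_{j,r}},\qquad\mu_{j,r}\in\Lambda .$$
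For $\mu=\sum n_gg$, the symbol $(1+z)^\mu$ means $\prod_g(1+gz)^{n_g}$, expanded by the binomial series. For $z=t^jb_r$ it equals $1+\mu z+O(2j)$, so the product converges.

Let $\bar\varepsilon$ be the reduction of $\varepsilon$ modulo $p$. For $j\ge N$ it maps $Q_j$ into $1+t^{j-N}\mathcal L$, and on successive quotients it induces the reduction $\Lambda^m\to\mathbb F_p[G]^m$. So it maps $Q_j$ onto $1+t^{j-N}\mathcal L$.

For $z=t^jb_r$ we have $\bar\varepsilon(pz)=1+\bar z^p$, and $z^p=O(2j)$. We may therefore choose $a(z)\in Q_{2j-\kappa}$ with $\bar\varepsilon(a(z))=\bar\varepsilon(pz)$. Extend $a$ to a continuous $\Lambda$-linear endomorphism of $Q_N$. It is small, and $a_{ij}=0$ for $i\le j$. The sequence
$$0\to Q_N\xrightarrow{\,p-a\,}Q_N\xrightarrow{\ \bar\varepsilon\ }1+\mathcal L\to0$$
is exact, because it is exact on graded pieces.

Define continuous $\Lambda$-linear maps on $Q_N$ by
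$$\iota_0(y)=p^{-1}\log\varepsilon((p-a)y),\qquad\iota_1(y)=\theta(\varepsilon(y)),\qquad\iota'(y)=d\varepsilon(y)/\varepsilon(y).$$
The first makes sense because $\varepsilon((p-a)y)\in1+pA$. Directly from the definitions,
$$(p-\varphi)\,\iota_0=\iota_1\,(p-a),\qquad p\,d\,\iota_0=\iota'\,(p-a).\tag{4.6}$$

So $\iota_0$ and $(\iota_1,\iota')$ define a map of complexes from $[Q_N\xrightarrow{p-a}Q_N]$, in degrees $0,1$, to $\Sigma$. On $H^1$ it induces the symbol map on $1+\mathcal L$. Let
$$D=\mathrm{Cone}\big([Q_N\to Q_N]\to\Sigma\big)[1].$$
The group $C$ is the product of $\mathbb Z$ and a profinite group, so its pro-$p$ subgroup $1+\mathcal L$ injects into $\varprojlim C/p^n$. The quotient is $C_{\mathcal L}\otimes\mathbb Z_p$. By Proposition 3.3, $D$ satisfies condition (a) of Proposition 2.6.

**Lemma 4.7.** *For $z=t^jb_r$ with $j\ge N$,*
$$\iota_0(z)=z+O(2j),\qquad\iota_1(z)=z+O(2j),\qquad\iota'(z)=O(j).$$

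*Proof.* We have $(1+z)^p=1+pz+O(2j)$. Both $\varepsilon(a(z))$ and $\varphi(1+z)$ are $1+O(2j)$. So the two quotients
$$(1+z)^p/\varepsilon(a(z)),\qquad(1+z)^p/\varphi(1+z)$$
are $1+pz+O(2j)$. They are also congruent to $1$ modulo $p$. Hence each has the form $1+py$ with $y=z+O(2j)$. Since $p^{k-1}/k\in\mathbb Z_p$ for all $k\ge1$, we get $p^{-1}\log(1+py)=y+O(2j)$. This proves the first two estimates. The third follows from $\iota'(z)=dz/(1+z)$. ∎

(4.8) The two determinants in Proposition 4.4 may both vanish at $T=1/p$. We remove such common zeros by a homotopy.

Let $J'$ be the endomorphism of $Q'$ equal to the identity on $P'$ and to $1-\varphi'$ on $Q_N'$. Lemma 4.3 applies to $J'$. In particular we have a projection
$$\mathrm{pr}:Q'\to Q'/(1-\varphi')Q_N'\cong P'.$$
Let $h:Q'\to Q$ be $\Lambda$-linear, zero on $Q_N'$, and with image in $p\bigoplus_{1\le i\le n}\Lambda^mt^i$ for some $n$. Put
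$$\alpha=\varphi+p\,hd,\qquad\beta=\varphi'+dh,\qquad g=\mathrm{pr}\circ(1-\beta)|_{P'} .$$

We claim that $h$ can be chosen so that $\det_\chi g\ne0$ for all $\chi\ne1$. For such $\chi$ we have $H^2(\Sigma)_\chi=0$. So $P'_\chi$ is spanned by the images of $g_0=\mathrm{pr}\circ(1-\varphi')|_{P'}$ and $\mathrm{pr}\circ d$. Since $P'$ is finitely generated, for large $n$ this remains true when $d$ is restricted to degrees at most $n$.

Hence some map $h_\chi$ on $\chi$-parts has the property that $\mathrm{pr}\circ d\circ h_\chi$ carries $\ker g_0$ isomorphically onto a complement of the image of $g_0$, and vanishes on a complement of $\ker g_0$. Then $g_0-\mathrm{pr}\circ d\circ h_\chi$ is invertible. Thus $\det_\chi g$ is a nonzero polynomial in the entries of $h$. The product of these polynomials over $\chi\ne1$ cannot vanish on the whole $\mathbb Z_p$-lattice of permitted maps $h$. This proves the claim, and we fix such an $h$.

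The map $dh$ has finitely many nonzero columns, so it is small. The maps $hd$ and $h\iota'$ have finitely many nonzero rows. By (4.1) and Lemma 4.7, their entries in column $j$ have valuation at least $(j-N-\kappa)/c$. So they are small too, with $c'=2c$.

For $T$ near $0$ put $k=T(1-T\varphi/p)^{-1}h$. Since $d\varphi=p\varphi'd$,
$$1-T\alpha/p=(1-T\varphi/p)(1-kd),\qquad1-T\beta=(1-T\varphi')(1-dk).$$
We have $\det_\chi(1-kd)=\det_\chi(1-dk)$. So Proposition 4.4 gives an identity of meromorphic functions
$$Z(\chi,T/p)=\det\nolimits_\chi(1-T\alpha/p)\big/\det\nolimits_\chi(1-T\beta).\tag{4.9}$$

(4.10) Apply the automorphism $(z,\omega)\mapsto(z-h\omega,\omega)$ to the middle term of $\Sigma$. This replaces $\varphi,\varphi'$ by $\alpha,\beta$ in the differentials. It replaces $\iota_1$ by $\iota_1-h\iota'$.

Let $J_0$ and $J_1$ be the endomorphisms of $Q$ that are the identity on $P$ and equal $\iota_0$ and $\iota_1-h\iota'$, respectively, on $Q_N$. By Lemma 4.7, and because $p$ divides $h$, Lemma 4.3 applies to both. By (4.6) and the definition of $J'$,
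$$(p-\alpha)J_0=J_1\begin{pmatrix}f&0\\ *&p-a\end{pmatrix},\qquad1-\beta=J'\begin{pmatrix}g&0\\ *&1\end{pmatrix}\tag{4.11}$$
for some endomorphism $f$ of $P$. The matrices refer to the decompositions $P\oplus Q_N$ and $P'\oplus Q'_N$.

The two copies of $Q'$ form a subcomplex of $D$. By (4.11) it is quasi-isomorphic to $[P'\xrightarrow{g}P']$, in degrees $0,1$. The quotient is quasi-isomorphic to
$$[\,Q/J_0Q_N\xrightarrow{p-\alpha}Q/J_1Q_N\,]\cong[P\xrightarrow{f}P],$$
in degrees $-1,0$. In particular $D$ is perfect.

Divide the first identity of (4.11) by $p$, and take Fredholm determinants in both identities. As $a$ is strictly triangular, $\det_\chi(1-a/p)=1$. We obtain
$$\det\nolimits_\chi(1-\alpha/p)\det\nolimits_\chi J_0=\det\nolimits_\chi J_1\det\nolimits_\chi(f/p),\qquad\det\nolimits_\chi(1-\beta)=\det\nolimits_\chi J'\det\nolimits_\chi g .$$
For $\chi\ne1$ the last quantity is nonzero, so we may put $T=1$ in (4.9). This gives
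$$\frac{\det_\chi f}{\det_\chi g}=L_S(\chi,1)\cdot\det\nolimits_\chi(p\mid P)\cdot\frac{\det_\chi J_0\,\det_\chi J'}{\det_\chi J_1}.$$
In particular $\det_\chi f\ne0$. By Lemma 4.3, the last factor comes from a single element of $K_1(\Lambda)$ for all $\chi$. Therefore
$$[D]'=\partial(f)'-\partial(g)'=\partial(\zeta_S^*)'+[P/pP]' .$$

Since $P/pP=H_{\mathcal L}$, this is condition (b) of Proposition 2.6 for $\ell=p$. Together with (2.7), it proves Theorem 1.5, granted Proposition 4.4.

## 5. Proof of Proposition 4.4

(5.1) The argument is Dwork's; compare [8, §5]. Fix $\chi$ and $n\ge1$. The basis $b_r$ identifies $B^\dagger_\chi$ with $R^\dagger\otimes(\Lambda^m)_\chi$. Let $\Phi_n(x)=\sum_{k\ge0}\Phi_{n,k}x^k$ be the matrix of $\varphi^n$. For $y\in(\Lambda^m)_\chi$,
$$\varphi^n(yt^j)=\sum_{k\ge0}\Phi_{n,k}(y)\,t^{p^nj-k}.$$
The same formula describes $\varphi'^n$ in the basis $dt/t$. So the traces of $\varphi^n$ on $Q_\chi$ and of $\varphi'^n$ on $Q'_\chi$ are
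$$\tau_n=\sum_{j\ge1}\mathrm{tr}\,\Phi_{n,(p^n-1)j},\qquad\tau_n'=\sum_{j\ge0}\mathrm{tr}\,\Phi_{n,(p^n-1)j}.$$
The sum of $\mathrm{tr}\,\Phi_n(\xi)$ over the $(p^n-1)$-st roots of unity is $(p^n-1)\tau'_n$. Also $\mathrm{tr}\,\Phi_n(0)=\tau_n'-\tau_n$. Hence
$$\sum_{\xi^{p^n}=\xi}\mathrm{tr}\,\Phi_n(\xi)=p^n\tau_n'-\tau_n .\tag{5.2}$$

(5.3) Let $\xi\in W(\mathbb F_{p^n})$ satisfy $\xi^{p^n}=\xi$. The fibre of $B^\dagger$ at $x=\xi$ is a finite étale $W(\mathbb F_{p^n})$-algebra. On it, $\varphi^n$ induces the unique linear lift of the $p^n$-power map. After extending scalars, this is pull-back by the $p^n$-power Frobenius on the functions on the geometric fibre.

By (1.1), the left side of (5.2) is therefore
$$\sum_{v\notin S,\ \deg v\,\mid\,n}(\deg v)\,\chi\big(\mathrm{Fr}_v^{\,n/\deg v}\big).$$
This is the coefficient of $T^n/n$ in $\log Z(\chi,T)$. Multiplying (5.2) by $T^n/n$, summing over $n$ and exponentiating proves Proposition 4.4. ∎
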